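\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\interior}{int}
\newcommand{\R}{\mathbb R}

\begin{document}

\title[On determining the entropy from discretizations]{On determining the entropy of three-dimensional autonomous systems from their discretizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 37B40; Secondary: 37B30, 37C10, 37M25}
\keywords{Topological entropy; discretization; Poincar\'e map; Conley index}

\begin{abstract}
Let $S$ be an isolated invariant set of a smooth flow in $\R^3$ with topological entropy $H>0$. No hyperbolicity or global section is assumed, and $S$ may contain equilibria of any kind. We prove that every continuous map within distance $\delta$ of the time-one map has entropy at least $H-C\delta^\alpha$ near $S$. If the map is a diffeomorphism from a fixed $C^r$-neighborhood of the time-one map, its entropy there is also at most $H+C\delta^\alpha$. For perturbed flows, the lower bound is carried by an eigenvalue of the homological Conley index of a Poincar\'e map. It follows that one-step numerical methods reproduce the entropy with an error bounded by a power of the step size. It also follows that the entropy, for instance that of the Lorenz system, is a locally H\"older function of the vector field wherever it is positive.
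\end{abstract}

\maketitle

\section{Introduction}

Let $v$ be a smooth vector field in $\R^3$, let $\phi$ be its flow, and let $S$ be an isolated invariant set. The amount of chaos in $S$ is measured by the topological entropy. In practice neither $\phi$ nor its Poincar\'e maps are known exactly. What is available is a map approximating a discretization $\phi^t$ for a moderate $t$.

The Conley index is designed for such data. Srzednicki \cite{srz}, extending \cite{msw}, showed how the homological Conley index of the Poincar\'e map of a rotating system can be read from an index pair of $\phi^t$ and suitable cycles, with no long-time integration. The index, in turn, yields periodic orbits and lower bounds for the entropy \cite{baker,dft}. This leaves open how much of the entropy can be recovered from approximate short-time data, and how accurate the data must be. Moreover, a rotating system has no equilibria, which excludes such basic examples as the Lorenz attractor.

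We answer these questions for all smooth systems in $\R^3$ with positive entropy. Theorem~\ref{thm:main} states that an error $\delta$ in the time-one map changes the entropy by at most $C\delta^\alpha$. The lower bound holds for all continuous approximations, and the upper bound for all smooth ones in a fixed $C^r$-neighborhood. The approximation need not come from a flow. Theorem~\ref{thm:index} states that Conley indices of Poincar\'e maps which survive every $\delta$-perturbation of the vector field already account for the whole entropy, up to $C\delta^\alpha$. As corollaries we obtain a convergence rate for the entropy of numerical schemes and the H\"older dependence of the entropy on the vector field.

The entropy is upper semicontinuous on $C^\infty$ diffeomorphisms, by Yomdin \cite{yomdin} and Newhouse \cite{newhouse}. On surfaces, Katok's horseshoes \cite{katok} make it continuous, but in dimension three it is not. Earlier results for flows and their discretizations assume uniform hyperbolicity. The entropy depends smoothly on an Anosov flow \cite{kkpw}, and Saghin and Yang \cite{sy} proved continuity at time-one maps of hyperbolic flows. The continuity theorem of Burguet, Liao, and Tong \cite{blt} in higher dimensions concerns diffeomorphisms whose measures of maximal entropy are hyperbolic, which never happens for a time-one map of positive entropy. We know of no earlier modulus of continuity at the time-one map of a general flow.

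Several ingredients of the proof come from other work. The principle that nearly maximal entropy forces uniform expansion for most of the time is due to Buzzi, Crovisier, and Sarig \cite{bcs1,bcs2}. It was made effective by Burguet, Luo, and Yang \cite{bly}, and Li and Liu \cite{ll} developed strong positive recurrence for flows with equilibria. We need a version for finite orbits, which we prove using Burguet's form \cite{burguet} of Yomdin's reparametrization lemma. Our regular times are a two-sided variant of Pliss times. Our boxes follow Katok's construction and satisfy covering relations in the sense of \cite{zg}. The new part is a counting argument with an exponentially small error, which passes between a flow and maps that preserve no flow direction.

Section~\ref{sec:basic} collects definitions and known results. The theorems and their corollaries are stated in Section~\ref{sec:main}. Section~\ref{sec:proof} contains the proofs and opens with an outline. A proof of the reparametrization lemma, in the form used here, is given in the appendix.

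\section{Basic notation and terminology}
\label{sec:basic}

\subsection{Maps, flows, and isolated invariant sets}
All vector fields and diffeomorphisms of $\R^3$ are of class $C^\infty$. Outside a fixed large ball the fields vanish and the diffeomorphisms are the identity. This is no restriction, since only a neighborhood of a compact set matters. The $C^r$-norm is denoted $\|\cdot\|_r$, and the flow of a field $w$ is denoted $\phi_w$. A diffeomorphism $G$ acts on $\R^3\times S^2$ by
\[
\widehat G(x,u):=\bigl(G(x),\,DG\,u/|DG\,u|\bigr),\qquad\text{where } DG\,u:=DG(x)u .
\]

For a compact set $N$ and a continuous map $G\colon N\to\R^3$, let $\Inv_GN$ be the set of points having a full orbit in $N$. The set $N$ is an \emph{isolating neighborhood} if $\Inv_GN\subset\interior N$. Every map uniformly close to $G$ has its invariant part in a prescribed neighborhood of $\Inv_GN$. A set is isolated invariant for a flow if and only if it is so for the time-one map (see the discussion of Proposition~2.6 in \cite{srz}). When $N$ is fixed, we write
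\[
\ent(G):=h_{\rm top}(G|_{\Inv_GN}),\qquad \ent(w):=\ent(\phi_w^1).
\]

A \emph{$\delta$-solution} of $w$ is a piecewise $C^1$ curve $\xi$ with $|\xi'-w(\xi)|\le\delta$.

\subsection{Entropy and Lyapunov exponents}
Let $f$ be a diffeomorphism. A \emph{$(t,\rho)$-ball} is a set $\{y: |f^i(y)-f^i(x)|\le\rho \text{ for } 0\le i\le t\}$. Put $N_t:=\bigcap_{i=0}^tf^{-i}(N)$. Besides the variational principle, we use three standard facts.

\smallskip\noindent
\textbf{(E1)} (Misiurewicz; see the proof of \cite[Thm.~8.6]{walters}.) Let $Y_k$ be $(t_k,\rho)$-separated sets, where $t_k\to\infty$. If the averages over $Y_k$ of the empirical measures of length $t_k$ converge to $\mu$, then $h_\mu(f)\ge\limsup t_k^{-1}\log\#Y_k$. In particular, for $\rho,\gamma>0$ and all large $t$, the set $N_t$ is covered by at most $e^{(\ent(f)+\gamma)t}$ $(t,\rho)$-balls.

\smallskip\noindent
\textbf{(E2)} (Ruelle's inequality \cite{ruelle}, applied to $f$ and $f^{-1}$.) An ergodic measure $\mu$ with $h_\mu(f)>0$ has a positive and a negative Lyapunov exponent. If $f$ is a time-$t$ map of a flow in $\R^3$, the exponents satisfy $\lambda_1\ge h_\mu(f)$, $\lambda_2=0$, and $\lambda_3\le-h_\mu(f)$.

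\smallskip\noindent
\textbf{(E3)} Call an arc \emph{$T$-short} if its images under $f^0,\dots,f^T$ have length at most~$1$. Let $\mu$ be an ergodic measure on a compact invariant set $X$ with exactly one positive exponent, counted with multiplicity. Then there is a smooth compact arc $\Gamma$ with
\[
h_\mu(f)\le\limsup_{T\to\infty}T^{-1}\log Z_T,
\]
where $Z_T$ is the least number of $T$-short subarcs covering $\Gamma\cap X$.

\smallskip
For (E3), take $\Gamma$ in a typical unstable manifold. By Ledrappier and Young \cite[\S7.2]{ly}, the conditional measures of typical $(T,\epsilon)$-balls in that manifold decay at an exponential rate which tends to $h_\mu(f)$ as $\epsilon\to0$. A $T$-short arc is covered by $O(T/\epsilon)$ such balls.

\subsection{Poincar\'e maps and the Conley index}
\label{ssec:conley}
A \emph{Poincar\'e map} of $w$ on a plane $\Sigma$ is a map $\Pi(z)=\phi_w^{T(z)}(z)$ from an open subset of $\Sigma$ into $\Sigma$. Here the \emph{return time} $T$ is smooth and positive, and $w$ is transverse to $\Sigma$ at $z$ and at $\Pi(z)$. We do not require the return to be the first one.

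For an isolated invariant set $S_0$ of $\Pi$, let $CH_*(S_0,\Pi)$ be the homological Conley index over $\mathbb Q$, that is, the Leray reduction of the index map (see \cite{srz}). The fixed point index of $\Pi^k$ at $S_0$ equals $\sum_i(-1)^i\operatorname{tr}CH_i(S_0,\Pi)^k$ \cite{mrozek}.

\subsection{Tame curves}
Fix an integer $r\ge2$. A regular curve $\sigma\colon[0,1]\to\R^3$ is \emph{tame} if $|\sigma^{(k)}|\le\frac1{10}\min|\sigma'|$ for $2\le k\le r$. Its \emph{size} is $\max|\sigma'|$. Restrictions to subintervals are always reparametrized affinely over $[0,1]$. This preserves tameness and does not increase the size. An interval $J$ is \emph{$(G,n,\rho)$-controlled} if $G^i\circ\sigma|_J$ is tame and of size at most $\rho$ for $0\le i\le n$.

\begin{prop}
\label{prop:yomdin}
Let $\|Df^{\pm1}\|\le e^R$ with $R\ge1$, let $\gamma>0$, and let $r>1+4R/\gamma$. For every large $q$ there are $\rho_q\in(0,1)$ and a $C^r$-neighborhood of $f^q$ with the following property. Let $G$ lie in that neighborhood, let $\sigma$ be tame of size at most $\rho_q$, and let $Y\subset[0,1]$. Write $(x_i,u_i):=\widehat G^i(\sigma(t),\sigma'(t)/|\sigma'(t)|)$.
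\begin{itemize}
\item[(a)] If each set $G^i\sigma(Y)$, $0\le i\le n$, lies in a ball of radius $\rho_q$, then $Y$ is covered by at most $e^{\gamma qn}$ $(G,n,\rho_q)$-controlled intervals.
\item[(b)] If $\sum_{i<n}\log^+|DG\,u_i|\le A$ for all $t\in Y$, then $Y$ is covered by at most $e^{A+\gamma qn}$ such intervals.
\end{itemize}
\end{prop}

This is essentially contained in \cite{burguet}. A proof is given in the appendix.

\section{The main theorem}
\label{sec:main}

Let $v$ be a vector field, put $f:=\phi_v^1$, and let $N$ be an isolating neighborhood for $f$. Put $S:=\Inv_fN$ and assume that
\[
H:=\ent(v)>0 .
\]

\begin{theorem}
\label{thm:main}
There are $r\in\mathbb N$, constants $C,\alpha>0$, and $C^r$-neighborhoods $\mathcal U$ of $v$ and $\mathcal V$ of $f$ such that the following holds for every $w\in\mathcal U$.
\begin{itemize}
\item[(a)] Every continuous map $G\colon N\to\R^3$ satisfies
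\[
\ent(G)\ge\ent(w)-C\max_N|G-\phi_w^1|^\alpha .
\]
\item[(b)] Every diffeomorphism $G\in\mathcal V$ satisfies
\[
\ent(G)\le\ent(w)+C\|G-\phi_w^1\|_0^\alpha .
\]
\end{itemize}
\end{theorem}

\begin{theorem}
\label{thm:index}
The constants can be chosen so that for every $w\in\mathcal U$ and every small $\delta>0$ there are a plane $\Sigma$, an integer $M\ge2$, and a number $\theta>0$ with
\[
\theta^{-1}\log M\ge\ent(w)-C\delta^\alpha
\]
and with the following property. Every field $w'$ with $\|w'-w\|_0\le\delta$ satisfies $\ent(w')\ge\theta^{-1}\log M$ and has a Poincar\'e map $\Pi$ on $\Sigma$ with return times at most $\theta$. This map has an isolated invariant set $S_0$, whose trajectories lie in $N$, such that $M$ is an eigenvalue of $CH_1(S_0,\Pi)$.
\end{theorem}

\begin{corollary}
For all $w,w'\in\mathcal U$,
\[
|\ent(w)-\ent(w')|\le C'\|w-w'\|_0^\alpha .
\]
In particular, the entropy of the Lorenz system on its global attractor is positive on an open set of (positive) parameters, and it is locally H\"older on that set.
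\end{corollary}

\begin{proof}
By Gronwall's inequality, $\|\phi_w^1-\phi_{w'}^1\|_0$ is bounded by a multiple of $\|w-w'\|_0$. Apply Theorem~\ref{thm:main}\,(a) in both directions. For the Lorenz system, let $N$ be a large trapping ellipsoid, which works for all nearby parameters.
\end{proof}

A \emph{one-step method of order $k\ge1$} for $v$ is a family of maps $\Psi_t$, smooth in $(t,x)$, with $\Psi_t=\phi_v^t+O(t^{k+1})$. Runge--Kutta methods are examples.

\begin{corollary}
Let $N'$ be an isolating neighborhood of $S$ for the flow, and let $\Psi_t$ be a one-step method of order $k$. Then, as $t\to0^+$,
\[
t^{-1}h_{\rm top}\bigl(\Psi_t|_{\Inv_{\Psi_t}N'}\bigr)=H+O(t^{k\alpha}).
\]
\end{corollary}

\begin{proof}
Shrink $N$ so that $\phi_v^s(N)\subset\interior N'$ for $|s|\le2$. Put $n:=\lceil1/t\rceil$, $w:=ntv$, and $G:=\Psi_t^n$. The usual global error estimate, applied also to the variational equations, gives $\|G-\phi_w^1\|_r=O(t^k)$. For small $t$ the set $\Inv_{\Psi_t}N'$ lies close to $S$, so it equals $\Inv_GN$. Since $\ent(w)=ntH$, Theorem~\ref{thm:main} gives the result.
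\end{proof}

Dimension three is the limit for such statements. The field $(v(x),y^2)$ in $\R^4$ has the isolated invariant set $S\times\{0\}$, of entropy $H$, and this set disappears when $y^2$ is replaced by $y^2+\delta$. In the same way, the product of a horseshoe with $y\mapsto y+y^2$ shows that a time-one map cannot be replaced by an arbitrary diffeomorphism of $\R^3$.

The order $r$ in our proof depends only on $H$ and $\|Df^{\pm1}\|$. The constants $C$ and $\alpha$ depend on a compactness argument and are not explicit. The case $H=0$ is not treated.

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:index}}
\label{sec:proof}

\subsection{An outline of the proof}
By (E3), the entropy of a diffeomorphism $G$ close to $f$ is bounded by the number of pieces into which $G$ or $G^{-1}$ stretches a curve. We count these pieces.

\smallskip\noindent
\textbf{1st step.} For a large $p$, we call a step of length $p$ good if it stays away from equilibria and is hyperbolic across the flow. Bad steps produce exponentially fewer pieces than $e^{Hp}$.

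\smallskip\noindent
\textbf{2nd step.} A time is regular if bad steps are rare in every time window adjacent to it. At regular times the curve has a uniform size and shape. An excursion between consecutive regular times contains a definite proportion of bad steps.

\smallskip\noindent
\textbf{3rd step.} A loop is an orbit segment which returns close to its initial position and direction, and whose excursions have length at most $L$. Loops can be concatenated in any order, and the concatenations are followed by orbits of every map that is exponentially close, in terms of $L$, to the time-one map.

\smallskip\noindent
\textbf{4th step.} Between two long excursions, an orbit splits into a number of loops and short excursions that is bounded independently of $L$. Long excursions are exponentially expensive, so loops account for the entropy up to $Ce^{-cL}$. Taking $L$ proportional to $\log(1/\delta)$ finishes the proof.

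\subsection{Good steps}
Fix $R\ge1$ with $\|Df^{\pm1}\|\le e^R$. By (E2), $H\le R$. Put
\[
\chi:=\frac H4,\qquad\eta:=\frac{H^2}{200R},\qquad K:=6+\Bigl\lceil\frac{108R}\chi\Bigr\rceil,\qquad\gamma:=\frac\eta{16K},
\]
and fix $r>1+4R/\gamma$. Let $\Theta_w(x,u):=|u\times w(x)|$. A pair $(x,u)$ is \emph{$p$-good} if
\begin{align}
&|Df^pu|\ge e^{\chi p},\label{g1}\\
&\|{\wedge^2}Df^p(x)\|\le e^{\chi p/2}|Df^pu|,\label{g2}\\
&|\det Df^p(x)|\le e^{-\chi p}|Df^pu|,\label{g3}\\
&\Theta_v\ge e^{-\chi p/2}\ \text{ at $(x,u)$ and at $\widehat f^p(x,u)$}.\label{g4}
\end{align}
Otherwise it is \emph{$p$-bad}. A point of a curve is good or bad according to its unit tangent vector.

\begin{prop}
\label{prop:bad}
Let $\rho>0$. For all large $p$ and every tame curve of size at most $1$, the $p$-bad points of the curve that lie in $N_p$ are covered by at most $e^{(H-\eta)p}$ $(p,\rho)$-balls.
\end{prop}

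\begin{proof}
Assume the contrary. Then there are $p_k\to\infty$, tame curves $\sigma_k$, and $(p_k,\rho)$-separated sets $Y_k\subset N_{p_k}$ of bad points of $\sigma_k$ with
\[
\liminf p_k^{-1}\log\#Y_k\ge H-\eta .
\]
Cover the space of probability measures on $N\times S^2$ by finitely many sets whose diameters tend to zero slowly with $k$. After passing to subsets and to a subsequence, we may assume that the $\widehat f$-empirical measures of length $p_k$ of all points of $Y_k$ converge uniformly to one invariant measure $\widehat\mu$. Its projection $\mu$ is carried by $S$, and $h_\mu(f)\ge H-\eta$ by (E1).

Put $\lambda(x,u):=\lim t^{-1}\log|Df^tu|$, which exists $\widehat\mu$-almost everywhere. We claim that
\begin{equation}
\label{eq:lambda}
\int\min\{H,\max(\lambda,0)\}\,d\widehat\mu\ge H-2\eta .
\end{equation}
Take a large $q$, then a large $n$, and put $b:=qn$. Define the continuous function
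\[
\Xi(x,u):=\min\Bigl\{H,\ \frac1b\sum_{i<n}\log^+|Df^q\,u_i|\Bigr\},\qquad (x_i,u_i):=\widehat f^{qi}(x,u).
\]
On a tame curve of size at most $\rho_q$, the points of $N_b$ with $\Xi\le s$ are covered by at most $e^{(s+2\gamma)b}$ $(f^q,n,\rho_q)$-controlled intervals. For $s<H$ this is Proposition~\ref{prop:yomdin}\,(b). For $s\ge H$ it follows from (E1) and Proposition~\ref{prop:yomdin}\,(a).

For large $k$ and each point of $Y_k$ there is a residue $i_0$ modulo $b$ such that the average of $\Xi$ over the times $i_0,i_0+b,\dots$ below $p_k$ is at most $\int\Xi\,d\widehat\mu+\gamma$. Cut $f^{i_0}\sigma_k$ into boundedly many tame curves of size at most $\rho_q$. Round the values of $\Xi$ up to multiples of $\gamma$, which leaves at most $e^{\gamma b}$ possibilities per block of length $b$. Applying the preceding bound block by block, we cover $Y_k$ by
\[
O\Bigl(\exp\bigl(p_k\textstyle\int\Xi\,d\widehat\mu+5\gamma p_k\bigr)\Bigr)
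\]
intervals. On each of them the reparametrized curves $f^i\sigma_k$, $i\le p_k$, have uniformly bounded derivatives, so each contains boundedly many points of $Y_k$. Hence $\int\Xi\,d\widehat\mu\ge H-\eta-5\gamma\ge H-2\eta$. Let $n\to\infty$ and then $q\to\infty$. Since $q^{-1}\log^+|Df^qu|\to\max(\lambda,0)$ in $L^1(\widehat\mu)$, Birkhoff's theorem gives \eqref{eq:lambda}.

Let $W$ be the set of pairs $(x,u)$ such that $\lambda(x,u)>0$ and the ergodic component of $\mu$ at $x$ has entropy at least $H/2$. Each of these two conditions fails on a set of measure at most $2\eta/H$. Therefore
\[
1-\widehat\mu(W)\le 4\eta/H=H/(50R).
\]
By (E2), almost everywhere on $W$ we have $\lambda=\lambda_1\ge H/2$, $\lambda_2=0$, $\lambda_3\le-H/2$, and $\Theta_v>0$. All exponents lie in $[-R,R]$, so
\[
\int\lambda\,d\widehat\mu>\chi,\qquad\int(\lambda_1+\lambda_2-\lambda)\,d\widehat\mu<\frac\chi2,\qquad\int(\lambda_1+\lambda_2+\lambda_3-\lambda)\,d\widehat\mu<-\chi .
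\]
The quantities $\log|Df^pu|$ and $\log|\det Df^p|$ are Birkhoff sums of continuous functions, and $\log\|{\wedge^2}Df^p\|$ is subadditive. Thus \eqref{g1}--\eqref{g3} hold on $Y_k$ for large $k$.

It follows that \eqref{g4} fails on $Y_k$. One application of $\widehat f^{\pm1}$ multiplies $\Theta_v$ by at most $e^{3R}$. So $\Theta_v\le e^{-\chi p_k/4}$ during a proportion $\chi/(12R)$ of the time, and $\widehat\mu\{\Theta_v=0\}\ge H/(48R)$. This contradicts the bound on $1-\widehat\mu(W)$.
\end{proof}

\subsection{The choice of the iterate}
\label{ssec:choice}
Fix a large $q$ and put $\rho:=\rho_q$. Fix a multiple $p$ of $q$ so large that Proposition~\ref{prop:bad} and the covering in (E1) are available for the radius $\rho/3$. From now on, good means $p$-good. Put
\[
\omega:=e^{\chi p/18},\qquad\Lambda:=e^{2Rp},\qquad\vartheta:=\tfrac12e^{-\chi p/2}.
\]
Then $\omega^{K-6}\ge\Lambda^3$. We may assume that $\omega\ge8$ and $\eta p\ge8K\log2$. For $w\in\mathcal U$ and $G\in\mathcal V$, write
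\[
F:=\phi_w^p,\qquad g:=G^p,\qquad X:=\Inv_GN .
\]

If $\Theta_w(x,u)>0$, define the \emph{frame} of $(x,u)$ by
\[
e^0:=\frac{w(x)}{|w(x)|},\qquad e^2:=\frac{w(x)\times u}{|w(x)\times u|},\qquad e^1:=e^2\times e^0 .
\]
In the frames of $(x,u)$ and $\widehat F(x,u)$ the matrix of $DF$ is upper triangular. Its lower right block is
\begin{equation}
\label{eq:matrix}
\begin{pmatrix}a&c\\0&b\end{pmatrix},\qquad a=|DF\,u|\,\frac{\Theta'\,|w(x)|}{\Theta\,|w(F(x))|},\qquad b=\frac{\Theta\det DF}{\Theta'\,|DF\,u|},
\end{equation}
where $\Theta$ and $\Theta'$ are the values of $\Theta_w$ at the two pairs.

Choose $p$ large enough, and then $\mathcal U$ and $\mathcal V$ small enough, with $\phi_w^1\in\mathcal V$ for $w\in\mathcal U$, to obtain the following properties.
\begin{itemize}
\item[(i)] $X\subset N_p$, and the points $\phi_w^t(x)$ with $x\in X$ and $0\le t\le p+1$ lie in a fixed compact subset of $\interior N$.
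\item[(ii)] $\|DF^{\pm1}\|,\|Dg^{\pm1}\|\le\Lambda$. Hence $a\ge\Lambda^{-1}$ and $|b|,|c|\le\Lambda$.
\item[(iii)] If $(x,u)$ is good, then $\Theta_w\ge\vartheta$ at $(x,u)$, $\widehat F(x,u)$, and $\widehat g(x,u)$, and
\[
|Dg\,u|\ge8\omega,\qquad\|{\wedge^2}Dg(x)\|\le|Dg\,u|^2,\qquad a\ge\omega^6,\qquad|b|\le\omega^{-6}.
\]
\item[(iv)] On a tame curve of size at most $\rho$, the points of $X$ are covered by at most $e^{(H+2\gamma)p}$ $(g,1,\rho)$-controlled intervals. The bad ones are covered by at most $e^{(H+2\gamma-\eta)p}$ such intervals.
\end{itemize}
Property (iii) follows from \eqref{g1}--\eqref{g4}, \eqref{eq:matrix}, and $\Theta\le|w(x)|$. For (iv), note that the first $p$ images of a $(p,\rho/3)$-ball of $f$ under $G$ lie in balls of radius $\rho$. Then combine (E1) and Proposition~\ref{prop:bad} with Proposition~\ref{prop:yomdin}\,(a) for $G^q$.

Below, $C$ and the constants in $O(\cdot)$ may depend on the parameters already fixed. They do not depend on $w$, $G$, the curves, the lengths of orbits, or the integer $L$ introduced later.

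\subsection{Regular times and standard arcs}
Let $(x_j,u_j)$, $0\le j\le T$, be an orbit of $\widehat g$. Put $\beta_j:=0$ if $(x_j,u_j)$ is good and $\beta_j:=1$ otherwise. Given an integer $P_0\ge0$, put $Q_T:=0$ and
\[
P_{j+1}:=\max\{0,P_j+K\beta_j-1\},\qquad Q_j:=\max\{0,Q_{j+1}+K\beta_j-1\}.
\]
A time $j$ is \emph{regular} if $P_j=Q_j=0$. The segment between two consecutive regular times is an \emph{excursion}. Between any two regular times, $P$ and $Q$ depend only on that part of the orbit.

\begin{lemma}
\label{lem:regular}
\
\begin{itemize}
\item[(a)] If $t\le j\le t'$ and $t,t'$ are regular, then $P_j,Q_j\le\min\{j-t,t'-j\}$.
\item[(b)] If $Q_{t'}=0$ and there is no regular time in $(t,t')$, then
\[
t'-t-1\le P_t+2K\sum_{t\le j<t'}\beta_j .
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) The sequence $P$ drops by at most one per step, so $P_j\le t'-j$. Since $P_t=Q_t=0$, we also have $P_j\le K\sum_{t\le i<j}\beta_i\le j-t$. The case of $Q$ is symmetric.

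(b) We always have $P_{j+1}-P_j\le K\beta_j$, and $P_{j+1}-P_j=K\beta_j-1$ if $P_{j+1}>0$. Summing, we see that $P$ is positive at no more than $P_t+K\sum\beta_j$ times in $(t,t']$. Likewise, $Q$ is positive at no more than $K\sum\beta_j$ times in $[t,t')$.
\end{proof}

Let $\kappa>0$ be small. An \emph{$\ell$-arc at $(x,u)$} is a curve $s\mapsto x+su+\psi(s)$, $|s|\le\ell$, such that
\[
\psi\perp u,\qquad\psi(0)=\psi'(0)=0,\qquad|\psi^{(k)}|\le\kappa\ell^{1-k}\quad(2\le k\le r).
\]
A \emph{standard arc} is an $\ell_0$-arc. Its \emph{core} is the part within arclength $\ell_0/4$ of the center.

\begin{lemma}
\label{lem:arcs}
The numbers $\kappa$ and $\ell_0$ can be fixed so that the following holds.
\begin{itemize}
\item[(a)] A standard arc is tame, has size at most $\rho$, and contains an $(\ell_0/4)$-arc centered at each point of its core.
\item[(b)] Let $\Gamma_0$ be an $(\ell_0\omega^{-P_0}/4)$-arc at $(x_0,u_0)$. Then for $j\ge1$ there are $\ell_0\omega^{-P_j}$-arcs $\Gamma_j$ at $(x_j,u_j)$ with $\Gamma_j\subset g(\Gamma_{j-1})$.
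\end{itemize}
\end{lemma}

\begin{proof}
Consider an $\ell$-arc at $(x,u)$ with $\ell\le\ell_0$. Put $A:=|Dg\,u|$, let $u':=Dg\,u/A$, and let $B\colon u^\perp\to u'^\perp$ be $Dg$ followed by the orthogonal projection. Then $\|B\|\le\min\{\Lambda,\|{\wedge^2}Dg\|/A\}$.

Rescale lengths by $1/\ell$, so that $\|\psi\|_r\le\kappa$ on $[-1,1]$. The image of the arc is
\[
s\mapsto\bigl(As+O(\kappa+\ell)\bigr)u'+B\psi(s)+O(\ell),
\]
with errors measured in $C^r$. Hence it contains a graph over $[-A/2,A/2]$ whose $k$-th derivative is bounded by $\|B\|A^{-k}\kappa+O(\kappa^2+\ell)$ for $2\le k\le r$.

Rescale once more, by $1/\lambda$, where $\lambda\le\frac12A\min\{1,A/\|B\|\}$. The bound becomes $\kappa/2+O(\kappa^2+\ell)$. This is at most $\kappa$ if first $\kappa$ and then $\ell_0$ are small. So the image contains a $\lambda\ell$-arc.

By (ii) and (iii), we may take any $\lambda\le4\omega$ at a good step and any $\lambda\le\Lambda^{-3}/2$ at a bad step. The ratio $\omega^{P_j-P_{j+1}}$ is at most $\omega$ at a good step, and equals $\omega^{1-K}\le\Lambda^{-3}/8$ at a bad one. This proves (b), including the extra factor $4$ in the first step.

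The last claim in (a) is the same computation with the identity in place of $g$, after moving the center and rotating the axes by $O(\kappa)$. The other claims hold for small $\kappa$ and $\ell_0$.
\end{proof}

\subsection{Boxes along loops}
Fix $\tau\in(0,\frac14]$ with $\tau\|Dw\|_0\le\frac1{30}$ for all $w\in\mathcal U$. Let $\zeta>0$ be small. It will be fixed at the end of this subsection, and until then the constants do not depend on it. Partition $N\times S^2$ into finitely many, say $V$, \emph{cells} of diameter at most $\zeta^3$. Let $L\ge1$ be an integer and assume that
\begin{equation}
\label{eq:delta}
\|g-F\|_1\le\delta_L:=\zeta^3\omega^{-5L}.
\end{equation}

A \emph{loop} of length $n\ge1$ is an orbit $(x_j,u_j)$, $0\le j\le n$, of $\widehat g$ with $x_0\in X$ such that:
\begin{itemize}
\item with $P_0=0$ and $T=n$, the times $0$ and $n$ are regular;
\item all its excursions have length at most $L$;
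\item $(x_0,u_0)$ and $(x_n,u_n)$ lie in the same cell.
\end{itemize}
A \emph{separated family} consists of loops with the same length $n$ and the same cell which start in the core of one standard arc $\Gamma$, with $u_0$ its oriented tangent, and whose endpoints are more than $\ell_0/4$ apart along $g^n(\Gamma)$. Put
\[
E_j:=\min\{j,n-j,L\},\qquad\theta_n:=np+1+n\omega^{-2L}.
\]

Along a loop we have
\begin{equation}
\label{eq:depth}
P_j,Q_j\le E_j,\qquad|w(x_j)|\ge\Theta_w(x_j,u_j)\ge\vartheta\omega^{-P_j}.
\end{equation}
The first part is Lemma~\ref{lem:regular}\,(a). The bound on $\Theta_w$ holds at $j=0$, because the first step is good, and it holds after every good step. In a bad step $P$ grows by $K-1$. Since $\Theta_w\circ\widehat F\ge\Lambda^{-3}\Theta_w$, the new value of $\Theta_w$ is then at least
\[
\Lambda^{-3}\vartheta\omega^{-P_j}-C\delta_L\ge\vartheta\omega^{-P_j-K+1}.
\]

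We need an elementary fact about flow boxes.

\begin{lemma}
\label{lem:flowbox}
There is $c_0>0$ with the following property. Let $\xi$ be a $\delta$-solution of $w$, let $\nu:=|w(y)|>0$, and assume that $|\xi(t)-y|+\delta\le c_0\nu$. Then $|\xi'-w(y)|\le\nu/2$ within time $3\tau$ of $t$. If moreover $|t'-t|\le3\tau$ and both $\xi(t)$ and $\xi(t')$ are within $\epsilon$ of $y$, then
\[
|t'-t|\le4\epsilon/\nu,\qquad|(\xi(t')-\xi(t))\times w(y)|\le C\epsilon(\epsilon+\delta).
\]
\end{lemma}

\begin{proof}
As long as $|\xi'|\le3\nu/2$, we have $|\xi-y|\le(c_0+9\tau/2)\nu$. This gives $|\xi'-w(y)|<\nu/2$ if $c_0$ is small, and the first claim follows. It implies $\nu|t'-t|/2\le2\epsilon$. Hence between $t$ and $t'$ we have $|\xi-y|\le7\epsilon$ and $|\xi'-w(y)|\le C\epsilon+\delta$. Integration gives the last claim.
\end{proof}

Fix a separated family, and let $(x_*,u_*)$ be the initial pair of one of its loops. For each loop of the family, define $(\bar x_j,\bar u_j)$ to be $(x_j,u_j)$ for $0<j<n$, and $(x_*,u_*)$ for $j=0,n$. Let $\Sigma_j$ be the plane through $\bar x_j$ orthogonal to $w(\bar x_j)$. Give it the coordinates $z=(z^1,z^2)$ determined by the vectors $e^1,e^2$ of the frame of $(\bar x_j,\bar u_j)$. Define the box
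\[
B_j:=\{|z^1|\le r^u_j,\ |z^2|\le r^s_j\}\subset\Sigma_j,\qquad r_j^u:=\zeta\omega^{-3E_j-P_j},\qquad r_j^s:=\frac{\zeta\omega^{-4E_j-Q_j}}{4\Lambda^2}.
\]
The box $B_0=B_n$ is common to all loops of the family.

\begin{lemma}
\label{lem:cover}
Let $\xi$ be a $\delta_L$-solution with $\xi(t_j)=z\in\Sigma_j$, where $j<n$ and $|z|\le2\zeta\omega^{-3E_j}$. Then $\xi$ meets $\Sigma_{j+1}$ at exactly one time $t_{j+1}$ within $\tau$ of $t_j+p$. The crossing is transverse, and
\[
|t_{j+1}-t_j-p|\le\tau\omega^{-2E_j}.
\]
If $z\in B_j$, the point $\tilde z:=\xi(t_{j+1})$ satisfies
\begin{equation}
\label{eq:cover}
|\tilde z^2|\le r^s_{j+1}/2,\qquad\text{and}\qquad\pm\tilde z^1\ge2r^u_{j+1}\ \text{ if }z^1=\pm r_j^u .
\end{equation}
\end{lemma}

\begin{proof}
Write $E:=E_j$. The pairs $(\bar x_j,\bar u_j)$ and $(\bar x_{j+1},\bar u_{j+1})$ differ from $(x_j,u_j)$ and $\widehat F(x_j,u_j)$, respectively, by $O(\zeta^3\omega^{-5E})$. This follows from \eqref{eq:delta} and from the size of the cells, which matters only when $E\le1$. By \eqref{eq:depth}, the corresponding frames differ by $O(\zeta^3\omega^{-4E})$. Taylor's formula and Gronwall's inequality give
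\[
\xi(t_j+p)=\bar x_{j+1}+DF(x_j)(z^1e^1+z^2e^2)+O(\zeta^2\omega^{-5E}).
\]

Apply Lemma~\ref{lem:flowbox} with $y=\bar x_{j+1}$, $\nu\ge\omega^{-E}/C$, and $\epsilon=C\zeta\omega^{-3E}$. It shows that there is a unique transverse crossing, at a time $t_j+p+O(\zeta\omega^{-2E})$. It also shows that the motion from time $t_j+p$ to the crossing changes the component orthogonal to $w(y)$ by $O(\zeta^2\omega^{-5E})$. So, with $a,b,c$ as in \eqref{eq:matrix} at $(x_j,u_j)$,
\[
\tilde z=(az^1+cz^2,\ bz^2)+O(\zeta^2\omega^{-5E}).
\]
For small $\zeta$, the error term is smaller than both $ar_j^u/4$ and $r^s_{j+1}/4$. Moreover $|c|r_j^s\le ar_j^u/4$, by (ii) and $P_j\le E_j$.

It remains to check that $ar_j^u\ge4r^u_{j+1}$ and $4|b|r_j^s\le r^s_{j+1}$. We have $|E_{j+1}-E_j|\le1$. At a good step, $P$ and $Q$ change by at most one, while $a\ge\omega^6$ and $|b|\le\omega^{-6}$. At a bad step, $P_{j+1}-P_j=Q_j-Q_{j+1}=K-1$, while $a^{-1},|b|\le\Lambda\le\omega^{K-6}$. Both inequalities hold in either case.
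\end{proof}

We say that $\xi$ \emph{follows} a loop at times $t_0,\dots,t_n$ if
\[
|\xi(t_j)-x_j|\le4\zeta\omega^{-3E_j},\qquad|t_{j+1}-t_j-p|\le\tau .
\]
A solution which crosses the boxes of a loop as in Lemma~\ref{lem:cover} follows that loop, even with $3\zeta$ in place of $4\zeta$, and $t_n-t_0\le\theta_n$. By (i), it stays in $N$ during that time.

\begin{lemma}
\label{lem:separate}
Suppose that a $\delta_L$-solution $\xi$ follows two loops $(x_j)$ and $(y_j)$ of a separated family, at times $t_j$ and $t_j'$, and that $|t_0-t_0'|\le\tau$. Then the loops coincide and $|t_n-t_n'|\le\tau$.
\end{lemma}

\begin{proof}
Let $d_j$ be the distance from $x_j$ to $y_j$ along $g^j(\Gamma)$, and write $E:=E_j$. We show that
\begin{equation}
\label{eq:induction}
|t_j-t_j'|\le3\tau,\quad d_j\le\sqrt\zeta\,\omega^{-2E}\qquad\Longrightarrow\qquad|t_j-t_j'|\le\tau,\quad d_j\le C\zeta\omega^{-2E}.
\end{equation}
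Apply Lemma~\ref{lem:flowbox} with $y=x_j$ and $\epsilon=C\sqrt\zeta\,\omega^{-2E}$. It gives $|t_j-t_j'|\le C\sqrt\zeta\le\tau$ and
\[
|(\xi(t_j')-\xi(t_j))\times w(x_j)|\le C\zeta\omega^{-4E}.
\]
Therefore $|(y_j-x_j)\times w(x_j)|\le C\zeta\omega^{-3E}$.

By Lemma~\ref{lem:arcs}, $y_j$ lies on an $\ell$-arc at $(x_j,u_j)$ with $\ell\ge\ell_0\omega^{-E}/4$. Hence
\[
y_j-x_j=su_j+O(d_j^2\omega^E)=su_j+O(\zeta\omega^{-3E}),\qquad|s|\ge d_j/2 .
\]
Thus $d_j\,\Theta_w(x_j,u_j)\le C\zeta\omega^{-3E}$, and \eqref{eq:depth} gives \eqref{eq:induction}.

The hypothesis of \eqref{eq:induction} holds at $j=0$, since $d_0\le2\zeta^3$. As $d_{j+1}\le\Lambda d_j$ and $\zeta$ is small, the conclusion at $j$ implies the hypothesis at $j+1$. Finally $d_n\le C\zeta<\ell_0/4$, so the loops coincide.
\end{proof}

We now fix $\zeta$, and with it the number $V$ of cells. Neither depends on $L$.

\subsection{The lower bound}
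Let $H_L=H_L(w,G)$ be the supremum of $\theta_n^{-1}\log M$ over all separated families, where $M$ is the number of loops and $n$ is their length. If there is no family, put $H_L:=0$.

\begin{prop}
\label{prop:lower}
Assume \eqref{eq:delta}. If $G'\colon N\to\R^3$ is continuous and satisfies $|G'-\phi_w^1|\le\delta_L/C$ on $N$, then $\ent(G')\ge H_L$. In particular, $H_L\le\ent(w)$.
\end{prop}

\begin{proof}
Extend $G'$ to $\R^3$ with the same bound. For an orbit $y_i=G'^i(y)$, define
\[
\xi_y(i+t):=\phi_w^t(y_i)+t\,\bigl(y_{i+1}-\phi_w^1(y_i)\bigr),\qquad0\le t\le1 .
\]
This is a $\delta_L$-solution, and it depends continuously on $y$.

Take a separated family of $M$ loops of length $n$, and an infinite word in these loops. Concatenate the boxes accordingly, and denote them again by $B_0,B_1,\dots$. Let $y$ range over the segment $I_0:=\{z^2=0\}\cap B_0$, with $t_0=0$.

Suppose that on an interval $I_j\subset I_0$ the successive crossings $z_0,\dots,z_j$ of $\xi_y$ are continuous and lie in their boxes, and that $z_j^1$ takes both values $\pm r_j^u$. By Lemma~\ref{lem:cover}, the crossing $z_{j+1}$ is defined and continuous on $I_j$. By \eqref{eq:cover} and the intermediate value theorem, some compact subinterval $I_{j+1}$ has the same property for $j+1$. A point of $\bigcap_jI_j$ follows the whole word, and its forward orbit stays in $N$.

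Consider two such points whose orbits stay $\epsilon$-close up to time $k\theta_n+1$. Their curves $\xi$ are then $C\epsilon$-close up to time $k\theta_n$. If $C\epsilon\le\zeta\omega^{-3L}$, the first curve also follows the first $k$ letters of the second word. Lemma~\ref{lem:separate}, applied letter by letter, shows that the two words agree in their first $k$ letters.

So for every $k$ there are $M^k$ forward orbits in $N$ which are $(k\theta_n+1,\epsilon)$-separated. Every invariant measure on the set of points with forward orbit in $N$ is carried by $\Inv_{G'}N$. Hence $\ent(G')\ge\theta_n^{-1}\log M$.
\end{proof}

\subsection{The upper bound}
Put $\eta_0:=\eta/(8K)$.

\begin{prop}
\label{prop:upper}
There are constants $C,c>0$ such that the following holds for all large $L$. Assume \eqref{eq:delta}, and let $\mu$ be an ergodic measure of $g|_X$ with exactly one positive exponent. Then
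\[
p^{-1}h_\mu(g)\le\max\{H_L,H-\eta_0\}+Ce^{-cL}.
\]
\end{prop}

\begin{proof}
Take $\Gamma$ from (E3) and extend it slightly. Choose $P_0\ge1$ so large that every point of $\Gamma$ is the center of an $\ell_0\omega^{-P_0}$-arc in the extension. Fix $T$, and consider the orbits of length $T$ of the points of $\Gamma\cap X$ with their tangent vectors.

\smallskip\noindent
\emph{Cutting the orbits.} The part of an orbit before the first regular time is its \emph{head}, and the part after the last one is its \emph{tail}. If there is no regular time, the whole orbit is a tail. An excursion is \emph{long} if its length exceeds $L$.

Consider a maximal stretch made of excursions that are not long. From its initial time, go to the last regular time of the stretch at which the orbit lies in the initial cell. This part is a loop, possibly of length zero. Unless the stretch has ended, single out the next excursion and repeat the procedure from its end. The loops so obtained have distinct cells, so there are at most $V$ of them.

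Thus an orbit with a regular time has the form
\[
\text{head, loop, excursion, loop, }\dots\text{, excursion, loop, tail},
\]
and among any $V$ consecutive excursions in this list at least one is long. The \emph{pattern} of the orbit records the lengths of these parts and the cells of the loops.

\smallskip\noindent
\emph{Counting for one pattern.} We cover the points with a given pattern, part by part, by cores of standard arcs. Suppose the points lie in the core of a standard arc $\Gamma'$ at the beginning of a loop or an excursion. Among their images at the end of that part, choose a maximal set of points more than $\ell_0/4$ apart along the image of $\Gamma'$. By Lemma~\ref{lem:arcs}, each chosen point is the center of a standard arc contained in that image, and the intermediate preimages of this arc have length at most $3\ell_0$. By maximality, the cores of these arcs cover all the images. The head is treated in the same way, starting from $\Gamma$.

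For a loop of length $n\ge1$, the chosen points form a separated family. Since $H_L\le\ent(w)\le C$, their number is at most
\[
e^{H_L\theta_n}\le C\exp\bigl(n(pH_L+C\omega^{-2L})\bigr).
\]

For an excursion of length $m$, there are at most $2^m$ words $(\beta_j)$. By Lemma~\ref{lem:regular}\,(b), each contains at least $(m-1)/(2K)$ bad steps. Applying (iv) at every step, we cover the points by at most
\[
2^m\exp\Bigl((H+2\gamma)pm-\eta p\,\frac{m-1}{2K}\Bigr)\le Ce^{(H-2\eta_0)pm}
\]
$(g,m,\rho)$-controlled intervals. Each of them contains at most $4\rho/\ell_0+1$ chosen points.

The same bound holds for the head and the tail, with a constant $C_\Gamma$ depending on $\Gamma$ and $P_0$. For the tail we keep the controlled intervals themselves. Pulled back to $\Gamma$, the resulting arcs are $T$-short.

\smallskip\noindent
\emph{Summing over the patterns.} For $t\in(0,1]$, put
\[
s:=p\max\{H_L,H-\eta_0\}+C\omega^{-2L}+t .
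\]
Give each part the weight $e^{-s\cdot\text{length}}$ times the bound just obtained. The total weight of a loop, summed over lengths and cells, is at most $C/t$. An excursion of length $m$ has weight at most $Ce^{-\eta_0pm}$. The total weights of the head and the tail are finite.

In a pattern with $k$ excursions, their lengths add up to at least $L\lfloor k/V\rfloor$. We use one half of the exponent $\eta_0pm$ for this bound and the other half to sum over the lengths. This gives
\[
\sum_Te^{-sT}Z_T\le C_\Gamma+C_\Gamma\sum_{k\ge0}\Bigl(\frac{C_1}t\Bigr)^{k+1}\exp\Bigl(-\frac{\eta_0pL}2\Bigl\lfloor\frac kV\Bigr\rfloor\Bigr),
\]
where $C_1$ does not depend on $\Gamma$ or $L$. The series converges for
\[
t:=2C_1\exp\bigl(-\eta_0pL/(2V)\bigr),
\]
and this number is at most $1$ for large $L$. By (E3), $h_\mu(g)\le s$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
\label{ssec:end}
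First take $G=\phi_w^1$, so that \eqref{eq:delta} holds for every $L$. By (E2), Proposition~\ref{prop:upper} applies to all ergodic measures of positive entropy. Hence
\[
\ent(w)\le\max\{H_L,H-\eta_0\}+Ce^{-cL}.
\]
For $w=v$ and large $L$ this forces $H_L\ge H-Ce^{-cL}$. By Proposition~\ref{prop:lower}, we can therefore shrink $\mathcal U$ so that $\ent(w)\ge H-\eta_0/2$ for all $w\in\mathcal U$. The displayed inequality now gives
\begin{equation}
\label{eq:HL}
H_L(w,\phi_w^1)\ge\ent(w)-Ce^{-cL}
\end{equation}
for all $w\in\mathcal U$ and all $L$ larger than a constant.

For (a), let $\delta:=\max_N|G-\phi_w^1|$ be small and positive, and take the largest $L$ with $\delta\le\delta_L/C$. Then $e^{-cL}\le C\delta^\alpha$ for $\alpha:=c/(5\log\omega)$. Proposition~\ref{prop:lower} and \eqref{eq:HL} give the claim. For $\delta$ bounded away from zero, it suffices to enlarge $C$.

For (b), let $\delta:=\|G-\phi_w^1\|_0$, which we may again assume small and positive. The $C^2$-norms of $g$ and $F$ are bounded, so interpolation gives $\|g-F\|_1\le C\sqrt\delta$. Take the largest $L$ with $C\sqrt\delta\le\delta_L$. Let $\mu$ be an ergodic measure of $g|_X$ with positive entropy. If it has exactly one positive exponent, Propositions~\ref{prop:upper} and~\ref{prop:lower} yield
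\[
p^{-1}h_\mu(g)\le\max\{\ent(w),H-\eta_0\}+Ce^{-cL}\le\ent(w)+C\delta^{\alpha/2}.
\]

Otherwise $\mu$ has exactly one negative exponent, by (E2) and because the dimension is three. In that case apply the same argument to $-v$, $-w$, and $G^{-1}$. These have the same invariant sets in $N$ and the same entropies, and $\|G^{-1}-\phi_w^{-1}\|_0\le C\delta$. We may use the same $p$ in both directions, intersect the neighborhoods, and decrease $\alpha$. The variational principle gives (b). \qed

\subsection{Proof of Theorem~\ref{thm:index}}
Take $G=\phi_w^1$ and the largest $L$ with $C\delta\le\delta_L$. By \eqref{eq:HL}, there is a separated family of $M\ge2$ loops of length $n$ with
\[
\theta_n^{-1}\log M\ge\ent(w)-C\delta^\alpha .
\]
Put $\theta:=\theta_n$ and $\Sigma:=\Sigma_0$. If $\|w'-w\|_0\le\delta$, Proposition~\ref{prop:lower} gives $\ent(w')\ge\theta^{-1}\log M$.

The trajectories of $w'$ are $\delta_L$-solutions of $w$. So for each loop, Lemma~\ref{lem:cover} defines smooth transition maps $\Pi_j$ from a neighborhood of $B_j$ to $\Sigma_{j+1}$. Let $D_i\subset B_0$ be the set of points whose successive images lie in all the boxes $B_0,\dots,B_n$ of the $i$-th loop. The sets $D_i$ are compact, and they are disjoint by Lemma~\ref{lem:separate}. Near $D_i$, let $\Pi$ be the composition of the transition maps of that loop. This is a Poincar\'e map with return times at most $\theta$.

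Put $D:=\bigcup_iD_i$. Along a full orbit of $\Pi$ in $D$, every crossing has a predecessor and a successor in the boxes. By \eqref{eq:cover}, it is then interior to its own box. Hence $D$ is an isolating neighborhood. The trajectories through $S_0:=\Inv_\Pi D$ lie in $N$.

Fix a word of length $k$ in the loops. The fixed points of $\Pi^k$ with that itinerary correspond to the fixed points of the cyclic map $(z_j)\mapsto(\Pi_{j-1}(z_{j-1}))$ on the product of the $nk$ boxes. The two fixed point indices agree, as the triangular change of variables $z_j\mapsto z_j-\Pi_{j-1}(z_{j-1})$, $j\ge1$, shows.

The conditions \eqref{eq:cover} are convex and exclude fixed points on the boundary of the product. We may therefore deform each $\Pi_j$ linearly to
\[
z\mapsto(2z^1r^u_{j+1}/r^u_j,\ 0).
\]
The index is thus $\operatorname{sign}(1-2^{nk})=-1$. Summing over the words and using Subsection~\ref{ssec:conley}, we get
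\[
\sum_i(-1)^i\operatorname{tr}CH_i(S_0,\Pi)^k=-M^k\qquad(k\ge1).
\]
Hence $M$ is an eigenvalue of the index in an odd degree. Since $\Sigma$ is a plane, that degree is one. \qed

\appendix
\section{Proof of Proposition~\ref{prop:yomdin}}

Put $\Lambda_q:=e^{2Rq}$. On a small $C^r$-neighborhood of $f^q$ we have $\|DG^{\pm1}\|\le\Lambda_q$, and the derivatives of $G$ up to order $r$ are bounded. Below, $C_r$ denotes constants depending only on $r$.

Let $\sigma$ be tame of size at most $\rho_q$, with unit tangent $u$. Put $s:=\min|\sigma'|$ and $\varphi:=(G\circ\sigma)'$. By the chain rule, $|\varphi^{(r-1)}|\le\Lambda_qs/10+O(s^2)$. This is at most $\Lambda_qs$ if $\rho_q$ is small.

Divide $[0,1]$ into the sets
\[
Y_a:=\{t: a\le|DG\,u(t)|\le2a\},\qquad a=2^i/\Lambda_q,\quad i\ge0 .
\]
There are $O(Rq)$ non-empty ones. Fix $a$, and cut $[0,1]$ into at most $C_r\Lambda_q^{2/(r-1)}$ equal intervals of length $\lambda$, where $\lambda^{r-1}\le1/(4\Lambda_q^2)$. On each of them, the Taylor polynomial $\pi$ of $\varphi$ of degree $r-2$ satisfies
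\[
|(\varphi-\pi)^{(k)}|\le as\lambda^{-k}/4,\qquad0\le k\le r-1 .
\]

On $Y_a$ we have $3as/4\le|\pi|\le3as$. These two inequalities define at most $2r$ subintervals $J$. On each of them $as/2\le|\varphi|\le4as$, and Markov's inequality for polynomials gives $|\varphi^{(k)}|\le C_ras|J|^{-k}$. Cutting $J$ into $C_r$ equal parts makes $G\circ\sigma$ tame on each part, with size at most $4a\rho_q$. An interval $J$ reduced to a point is replaced by a sufficiently short one.

To bring the size down to $\rho_q$, cut each part into at most $5\max\{1,a\}$ equal pieces. In case (a) there is a cheaper way. Keep only the portion between the first and the last parameter whose image lies in the given ball. A tame curve with both endpoints in a ball of radius $\rho_q$ has size at most $3\rho_q$, so three pieces suffice.

Repeat the construction $n$ times, on the successive images, and sum over the sequences of values of $a$. In case (b), only sequences with $\prod\max\{1,a\}\le e^A$ occur. Apart from this product, each step contributes a factor of at most $C_rRq\,e^{4Rq/(r-1)}$. This is less than $e^{\gamma q}$ for large $q$. \qed

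\end{document}
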